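\documentclass[reqno,12pt]{amsart}

\usepackage[shortlabels]{enumitem}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\abs}[1]{\left\lvert {#1} \right\rvert}
\newcommand{\C}{{\mathbb{C}}}
\newcommand{\R}{{\mathbb{R}}}
\newcommand{\bP}{{\mathbb{P}}}
\newcommand{\sH}{{\mathcal{H}}}
\newcommand{\sM}{{\mathcal{M}}}
\newcommand{\sO}{{\mathcal{O}}}
\newcommand{\sX}{{\mathcal{X}}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}

\title[Levi-flat hypersurfaces are locally tangent to webs]
{Singular Levi-flat hypersurfaces are locally tangent to holomorphic webs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $H$ be an irreducible germ of a singular real-analytic Levi-flat hypersurface in $\C^n$. We prove that the Levi-foliation extends to a singular holomorphic web with a multivalued meromorphic first integral. The new case is that of a degenerate (dicritical) singularity. This answers a question of Brunella and a question of Cerveau and Lins Neto. Moreover, $H$ is a component of the pullback of an algebraic hypersurface induced by a curve in a Grassmannian. At a degenerate singularity the first integrals form the function field of a compact Riemann surface, and if the leaves are algebraic, then $H$ lies in a real-algebraic hypersurface. Our bound for the order of the web is sharp: for every $d \geq 2$ we construct a Levi-flat hypersurface in $\C^2$ with an isolated singularity whose Levi-foliation extends to a $d$-web and to no web of lower order.
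\end{abstract}

\maketitle

\section{Introduction}

Near a nonsingular point, a real-analytic Levi-flat hypersurface is a family of complex hypersurfaces depending on one real parameter. Making the parameter complex produces a holomorphic foliation of a full neighbourhood. How much of this survives at a singular point? Brunella~\cite{Br07} observed that the curves $z_2=(z_1+c)^2$, $c\in\R$, sweep out a Levi-flat hypersurface whose foliation extends only as a two-valued foliation, that is, as a web. We show that nothing worse can happen.

Throughout, $H$ is an irreducible germ at $0\in\C^n$, $n\geq 2$, of a real-analytic subvariety of dimension $2n-1$. We write $H^*$ for the points where $H$ is a real-analytic submanifold of that dimension. We assume $H$ is \emph{Levi-flat}, meaning that $H^*$ is foliated by complex hypersurfaces, the \emph{leaves} of the \emph{Levi-foliation}. The ideal of $H$ is generated by a real function $\rho(z,\bar z)$. The origin is a \emph{degenerate} singularity if $\rho(z,0)\equiv 0$. By a theorem of Pinchuk, Shafikov, and Sukhov~\cite{PSS}, this happens exactly when the origin is \emph{dicritical}, that is, in the closure of infinitely many leaves. We attach to $H$ an integer $m\geq 1$. In the degenerate case $m$ is the lowest degree in $\bar z$ of a monomial of $\rho$. Otherwise $m$ is the order of vanishing of $\rho(0,\bar z)$.

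Let $\sO=\C\{z\}$. A \emph{$d$-web}, or web of order $d$, is given by a symmetric differential
\[
\Omega=\sum_{\abs{\alpha}=d}a_\alpha(z)\,dz^\alpha ,
\]
with coefficients $a_\alpha \in \sO$ having no common factor, which near a generic point is a product of $d$ pairwise nonproportional integrable one-forms. Thus a $1$-web is a singular holomorphic foliation. The web is \emph{irreducible} if $\Omega$ is irreducible in $\sO[dz_1,\ldots,dz_n]$. It \emph{extends the Levi-foliation} if $\Omega$ vanishes on $T^{(1,0)}_qH$ for all $q\in H^*$ near the origin. A \emph{multivalued meromorphic first integral} of $\Omega$ is a polynomial $P\in\sO[t]$ of degree $d$ whose roots $t_1(z),\ldots,t_d(z)$ near a generic point are such that $\Omega$ is proportional to $dt_1\cdots dt_d$.

Extension of the Levi-foliation is one of the main questions of the local theory begun by Burns and Gong~\cite{BG}; see the introduction of~\cite{PSS2}. Brunella~\cite{Br07} extended it after lifting to the projectivized cotangent bundle. The resulting differential equation may be transcendental in the derivatives, and he asked whether it is in fact always algebraic in them. Cerveau and Lins Neto~\cite{CLN} proved that a foliation tangent to $H$ has a meromorphic first integral, and Brunella~\cite{Br12} gave a second proof. Cerveau and Lins Neto conjectured the same for webs; see \cite{FP11,DF} for the problem and partial results. Under conditions on the singular set, extensions were obtained by Lebl~\cite{Le13} and Fern\'andez-P\'erez~\cite{FP13}. The strongest result we know of is due to Shafikov and Sukhov~\cite{SS}. They obtain a web with a first integral if the singularity is nondicritical, if $H$ is real-algebraic, or if $H$ is swept out by hypersurfaces depending algebraically on a parameter. We need none of these hypotheses.

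\begin{thm}\label{thm:web}
Suppose $H$ is an irreducible germ at $0 \in \C^n$ of a real-analytic Levi-flat hypersurface. Then there exists an irreducible $d$-web $\Omega$ at the origin such that
\begin{enumerate}[(i)]
\item $\Omega$ extends the Levi-foliation, and $d\leq m$,
\item $\Omega$ has a multivalued meromorphic first integral,
\item $\Omega$ divides every web that extends the Levi-foliation.
\end{enumerate}
\end{thm}

The equation $\Omega=0$ is polynomial in the derivatives, so (i) answers Brunella's question. By (ii) and (iii), every irreducible web tangent to $H$ has a first integral, which answers the question of Cerveau and Lins Neto. Irreducibility is needed there, since a web can be multiplied by an unrelated foliation. At a degenerate singularity $\rho$ vanishes to order at least $2m$, so $d$ is at most half the multiplicity of $\rho$.

Lebl~\cite{Le15} studied the Levi-flat hypersurfaces of projective space that are induced by a real curve in the Grassmannian of hyperplanes. They turn out to provide local models for all the others. Identify $\zeta\in\C^{e+1}$ with $\zeta_0+\zeta_1t+\cdots+\zeta_et^e$, regarded as a binary form of degree $e$. For $t\in\bP^1$ let $\Pi_t$ be the hyperplane of forms that vanish at $t$. Using the resultant, put
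\[
\sH_e=\{\zeta\in\C^{e+1}:\Res(\zeta,\bar\zeta)=0\}.
\]
This algebraic Levi-flat cone consists of the hyperplanes $\Pi_t$, $t\in\R\cup\{\infty\}$, and of the lower-dimensional set of forms with a pair of conjugate zeros.

By a \emph{first integral of $H$} we mean a quotient $a/b$ of real-analytic germs restricted to $H$, with $b\not\equiv0$ on $H$, that is locally constant on the leaves. First integrals form a field $k$.

\begin{thm}\label{thm:model}
Let $H$ be as above. There exist an integer $1\leq e\leq m$ and a holomorphic germ $F\colon(\C^n,0)\to\C^{e+1}$, whose image lies in no $\Pi_t$, such that
\begin{enumerate}[(i)]
\item $F$ takes each leaf near the origin into some $\Pi_t$, $t\in\R\cup\{\infty\}$,
\item $F^{-1}(\sH_e)$ is a proper subvariety, and $H$ is one of its irreducible components.
\end{enumerate}
If the origin is a degenerate singularity, then also
\begin{enumerate}[(i),resume]
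\item $F(0)=0$,
\item $k$ is the field of meromorphic functions on a compact Riemann surface.
\end{enumerate}
\end{thm}

In contrast, for $\Im z_1=0$ every meromorphic germ in $z_1$ is a first integral. So a degenerate singularity forces the family of leaves to be algebraic, although the individual leaves may be transcendental. When they are not, we obtain the following.

\begin{thm}\label{thm:alg}
Let $H$ be as above, with a degenerate singularity at the origin. If every leaf near the origin lies in a complex algebraic hypersurface, then $H$ lies in a real-algebraic hypersurface.
\end{thm}

For hypersurfaces of $\bP^n$ induced by curves of hyperplanes this is due to Lebl~\cite[Theorem 1.2]{Le15}, and the nonalgebraic example in that paper shows that degeneracy is needed. Other results of Chow type~\cite{Le12,FMR} are global, and assume that the Levi-foliation extends to a foliation or that the singular set is small.

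Our argument bears some resemblance to Lebl's proof of that theorem. At a degenerate singularity he expands the defining function into bihomogeneous parts, which are polynomials, and these vanish on the leaves one by one because the leaves are linear. For curved leaves they do not. We expand in $w=\bar z$ only, treat the homogeneous parts as polynomials over the field of meromorphic germs in $z$, and factor the whole series over the algebraic closure of that field. The coefficients of a factor are algebraic over the meromorphic germs by construction, and Levi-flatness makes them first integrals. The use of the complexified hypersurface and its two projections follows Brunella~\cite{Br07,Br12}. The idea of reading a first integral off the Segre varieties appears in~\cite{SS}.

\begin{example}
Let $H\subset\C^2$ be given by $\Im (z_2\bar z_1^2)=0$. Up to a constant,
\[
\rho(z,w)=z_1^2w_2-z_2w_1^2=z_1^2\Bigl(w_2-\frac{z_2}{z_1^2}\,w_1^2\Bigr).
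\]
The part of lowest degree in $w$ carries no information. The first integral $z_2/z_1^2$ appears as the next coefficient of the normalized factor.
\end{example}

Lebl~\cite{Le13} proved that the Levi-foliation extends to a foliation if the singular set has dimension $2n-4$ and only finitely many germs of complex hypersurfaces in $H$ pass through the point. Our last result shows that the second hypothesis cannot be removed, and that the bound $d\leq m$ is sharp.

\begin{thm}\label{thm:example}
For $d\geq2$, the set
\[
H=\bigl\{\bigl(\xi,\;u\xi+(u^d-2)\,\bar u\,\xi^d\bigr):\xi,u\in\C,\ \abs{u^d-2}=1\bigr\}\subset\C^2
\]
defines an irreducible germ at the origin of a real-analytic Levi-flat hypersurface with $H^*=H\setminus\{0\}$. For this germ $m=d$, and the web of Theorem~\ref{thm:web} has order exactly $d$. In particular, no singular holomorphic foliation extends the Levi-foliation.
\end{thm}

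\section{Functions constant along the fibres}\label{sec:fibres}

This section is algebraic and does not use Levi-flatness. We show that the meromorphic functions on a hypersurface that are constant along the fibres of a projection form a finite extension of the functions on the base, even when the projection is not proper.

We use three standard facts about derivations of fields of characteristic zero.
\begin{enumerate}[(D1)]
\item A derivation extends uniquely to an algebraic extension. If it preserves the ground field, then it preserves every intermediate field.
\item Suppose a derivation $\delta$ preserves a subfield $N$, and $h$ is algebraic over $N$ with $\delta h=0$. Then $\delta$ kills the coefficients of the monic minimal polynomial of $h$ over $N$. Otherwise differentiation would give a relation of lower degree.
\item A quotient of formal power series over a field is constant if all its partial derivatives vanish.
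\end{enumerate}
For (D3), write the quotient as $a/b$ with $a,b$ coprime and nonzero. Then $a$ divides all its partial derivatives, so comparing orders shows that $a$ is a unit. The same holds for $b$. Hence $a/b$ is a power series with zero derivatives.

Write $x=(x',x_n)$ for $n$ variables. We consider Noetherian unique factorization domains $B\subset A$ and an irreducible $r\in A$ in one of three situations:
\begin{enumerate}[(A)]
\item $B=\C\{z\}$, $A=\C\{z,x\}$, and $r|_{x=0}\equiv0$,
\item $B=\C[t]$, $A=\C\{x\}[t]$, and $r|_{x=0}\equiv0$,
\item $B=\C\{z\}$, $A=\C\{z,x'\}[x_n]$, and $r$ is monic of degree $\mu\geq1$ in $x_n$.
\end{enumerate}
In cases (A) and (B), expand $r=r_\mu+r_{\mu+1}+\cdots$ into homogeneous polynomials in $x$ with coefficients in $B$, where $r_\mu\neq0$. We assume that the monomial $x_n^\mu$ occurs in $r_\mu$, which is true after a generic linear change of $x$. In all cases $r$ does not divide $r_{x_n}$: compare orders in $x$ in (A) and (B), and degrees in $x_n$ in (C).

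Let $Q$ be the fraction field of $B$ and $Q^a$ an algebraic closure. Put
\[
\hat A=Q^a[[x]]\ \text{ in (A) and (B)},\qquad \hat A=Q^a[[x']][x_n]\ \text{ in (C)}.
\]
Then $A\subset\hat A$. In the unique factorization domain $\hat A$, the element $r$ is a unit times a product of at most $\mu$ irreducible monic polynomials in $x_n$ over $Q^a[[x']]$. In (A) and (B) we take these to be Weierstrass polynomials. Call them the \emph{branches} of $r$. If $\sigma$ is a branch, then $\hat A/(\sigma)$ is a domain, and it is free over $Q^a[[x']]$ with basis $1,x_n,\ldots,x_n^{\deg\sigma-1}$. The Galois group of $Q^a$ over $Q$ acts on the coefficients of $\hat A$, fixes $A$, and permutes the branches.

The first lemma says that a single formal branch detects the whole hypersurface.

\begin{lemma}\label{lemma:inj}
If $\sigma$ is a branch of $r$, then $A\cap\sigma\hat A=rA$.
\end{lemma}

\begin{proof}
Consider (A) and (B). The ideal $\mathfrak p=(x_1,\ldots,x_n)$ of $A$ is prime, with $A/\mathfrak p=B$, and $A_{\mathfrak p}$ is a regular local ring of dimension $n$. Elements of $A\setminus\mathfrak p$ are units of $\hat A$. So we have a local homomorphism $A_{\mathfrak p}\to\hat A$ of regular local rings of the same dimension, and $\mathfrak p$ generates the maximal ideal of $\hat A$. Such a homomorphism is flat~\cite[Theorem 23.1]{Ma}. Hence $\hat A$ is flat over $A$.

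Let $g\in A\setminus rA$. Multiplication by $g$ is injective on the domain $A/rA$, so by flatness it is injective on $\hat A/r\hat A$. If $\sigma$ divided $g$, then $g$ would annihilate the nonzero class of $r/\sigma$. Thus $g\notin\sigma\hat A$.

In case (C), the domain $A/rA$ is integral over $\C\{z,x'\}$, so each of its nonzero ideals contains a nonzero element of $\C\{z,x'\}$. The kernel of $A/rA\to\hat A/(\sigma)$ contains no such element, and so it is zero.
\end{proof}

Let $\sM$ be the fraction field of $A/rA$. By the lemma, $\sM$ contains $Q$, and each branch $\sigma$ gives a $Q$-embedding $\iota_\sigma$ of $\sM$ into the fraction field of $\hat A/(\sigma)$. The operators
\[
\delta_j=\frac{\partial}{\partial x_j}-\frac{r_{x_j}}{r_{x_n}}\frac{\partial}{\partial x_n},\qquad j=1,\ldots,n-1,
\]
kill $r$ and so define derivations of $\sM$. Let $E\supset Q$ be their common kernel.

\begin{lemma}\label{lemma:finite}
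For every branch $\sigma$ we have $\iota_\sigma(E)\subset Q^a$. The degree of $E$ over $Q$ is at most $\mu$.
\end{lemma}

\begin{proof}
Write $r=\sigma\tau$. Then
\[
r_{x_n}\sigma_{x_j}-r_{x_j}\sigma_{x_n}=\sigma\,(\tau_{x_n}\sigma_{x_j}-\tau_{x_j}\sigma_{x_n}),
\]
and $\sigma$ does not divide $r_{x_n}$ by Lemma~\ref{lemma:inj}. So the formula for $\delta_j$ also defines a derivation of the fraction field of $\hat A/(\sigma)$, compatible with $\iota_\sigma$. That field is a finite extension of the fraction field $N$ of $Q^a[[x']]$, and on $N$ we have $\delta_j=\partial/\partial x_j$. If $h\in E$, then by (D2) and (D3) the minimal polynomial of $\iota_\sigma(h)$ over $N$ has coefficients in $Q^a$. Therefore $\iota_\sigma(h)\in Q^a$.

In particular $E$ is algebraic over $Q$. Every $Q$-embedding of $E$ into $Q^a$ is then of the form $\gamma\circ\iota_\sigma$ with $\gamma$ in the Galois group. For $a/b\in E$, the equation $\iota_\sigma(a/b)=c$ means that $\sigma$ divides $a-cb$. Applying $\gamma$, we see that $\gamma\circ\iota_\sigma=\iota_{\gamma\sigma}$ on $E$. There are at most $\mu$ branches, hence at most $\mu$ embeddings.
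\end{proof}

\section{Extending the Levi-foliation}\label{sec:web}

We first set up the complexification; see~\cite[Chapter V]{Na} for the facts on real-analytic germs. Identify complex-valued real-analytic germs with $\C\{z,w\}$ by $w=\bar z$. Complex conjugation becomes the involution $g^*(z,w)=\bar g(w,z)$, and $\rho^*=\rho$. The germs vanishing on $H$ form the ideal $(\rho)$. It is prime, for if $gh$ vanishes on $H$, then so does the product of the real functions $\abs{g}^2$ and $\abs{h}^2$. If $g\notin(\rho)$, then the germ of $H\cap\{g=0\}$ has dimension less than $2n-1$, and so $\{g\neq0\}$ is dense in $H^*$ near the origin.

Let $\sM$ be the fraction field of $\C\{z,w\}/(\rho)$ and $K$ the fraction field of $\sO$. Choose generic linear coordinates and apply \S\ref{sec:fibres} with $x=w$ and $Q=K$. If the origin is degenerate, we are in case (A) with $r=\rho$. Otherwise we are in case (C), with $r$ the Weierstrass polynomial of $\rho$ in $w_n$. In both cases $\mu=m$, the field $\sM$ is the one from \S\ref{sec:fibres}, and $r$ is a unit times $\rho$. Hence quotients of first derivatives of $r$ and of $\rho$ agree in $\sM$.

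We have $\rho_{w_n}\notin(\rho)$, and by conjugation $\rho_{z_n}\notin(\rho)$. For $j<n$ put
\[
p_j=\frac{\rho_{z_j}}{\rho_{z_n}},\qquad
X_j=\frac{\partial}{\partial z_j}-p_j\frac{\partial}{\partial z_n},\qquad
Y_j=\frac{\partial}{\partial w_j}-p_j^*\frac{\partial}{\partial w_n}.
\]
The $Y_j$ are the derivations $\delta_j$. By Lemma~\ref{lemma:finite}, their common kernel $E \subset \sM$ satisfies
\begin{equation}\label{eq:deg}
[E:K]\leq m .
\end{equation}

On $H'=H\cap\{\rho_{z_n}\neq0\}\subset H^*$, the $X_j$ span $T^{(1,0)}H$ and the $Y_j$ are their conjugates. So the field of first integrals is
\[
k=\{h\in E: X_jh=0\text{ for all }j\},
\]
and $k^*=k$. The bracket
\[
[X_i,Y_j]=(Y_jp_i)\frac{\partial}{\partial z_n}-(X_ip_j^*)\frac{\partial}{\partial w_n}
\]
lies in the span of the $X$'s and $Y$'s only where it vanishes. As $H$ is Levi-flat, $Y_jp_i=0$ on $H'$, and therefore in $\sM$. Thus
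\[
L:=K(p_1,\ldots,p_{n-1})\subset E .
\]
By \eqref{eq:deg}, the slopes of the leaves are algebraic over $K$.

Fix a branch $\sigma$ of $r$, and use $\iota_\sigma$ to identify $E$ with a subfield of $K^a$. Extend $\partial_j=\partial/\partial z_j$ to $K^a$ by (D1), and put $D_j=\partial_j-p_j\partial_n$. The derivations $D_j$ and $X_j$ agree on $K$, hence on $E$. They preserve every field between $L$ and $E$.

Theorem~\ref{thm:web} rests on the following lemma.

\begin{lemma}\label{lemma:integral}
The field $k\cap L$ contains a nonconstant element.
\end{lemma}

\begin{proof}
Let $D_j$ act on the coefficients of $\hat A$. By the definition of $\iota_\sigma$, the branch $\sigma$ divides $r_{z_j}-p_jr_{z_n}=D_jr$. Write $r=\sigma\tau$, so that $\sigma$ divides $\tau D_j\sigma$. It does not divide $\tau$, since otherwise it would divide $r_{w_n}$, contrary to Lemma~\ref{lemma:inj}. So $\sigma$ divides $D_j\sigma$. As $\sigma$ is monic, $D_j\sigma$ is a polynomial in $w_n$ of smaller degree. Consequently
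\[
D_j\sigma=0,\qquad j=1,\ldots,n-1 .
\]
That is, every coefficient of $\sigma$, as a power series in $w$, is killed by all the $D_j$.

Suppose all these coefficients were in $\C$. Then $r_{z_n}=\sigma\,\partial_n\tau$, and Lemma~\ref{lemma:inj} would give $r_{z_n}\in(r)$, which is false. So some coefficient $c\in K^a$ is not in $\C$. By (D2), the coefficients of the minimal polynomial of $c$ over $L$ belong to $k\cap L$. They are not all in $\C$, because $\C$ is algebraically closed.
\end{proof}

For $f\in k\setminus\C$, write the minimal polynomial of $f$ over $K$ as
\[
P(z,t)=f_0(z)+f_1(z)t+\cdots+f_e(z)t^e,
\]
where the $f_j\in\sO$ have no common factor. Then $P$ is irreducible in $\sO[t]$, and $e\leq m$ by \eqref{eq:deg}. We regard $P$ as a binary form of degree $e$, so that $P(z,\infty)=f_e(z)$.

\begin{lemma}\label{lemma:levels}
Let $f\in k\setminus\C$ and let $P$ be as above.
\begin{enumerate}[(i)]
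\item We have $\partial_nf\neq0$ and $p_j=\partial_jf/\partial_nf$. In particular $L\subset K(f)$.
\item For every $t\in\bP^1$, $P(\cdot,t)\not\equiv0$.
\item Each leaf in a small neighbourhood of the origin lies in $\{P(\cdot,t)=0\}$ for some $t\in\bP^1$. If $f^*=f$, we can take $t\in\R\cup\{\infty\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $\partial_jf=p_j\partial_nf$. If $\partial_nf=0$, then $f$ is algebraic over $\C$ by (D2) and (D3), and hence constant. This proves (i). If $P(\cdot,t_0)\equiv0$ with $t_0\in\C$, then $t-t_0$ divides $P$, so $f=t_0$. Since also $f_e\not\equiv0$, we obtain (ii).

Write $f=a/b$. Near a point of $H'\cap\{b\neq0\}$, the function $f$ has a constant value $t$ on the local leaf, and $P(z,f)=0$ on $H$. So $P(\cdot,t)$ vanishes on an open piece of the leaf, and hence on the whole leaf. If $f^*=f$, then $t$ is real. Such points are dense in $H^*$ near the origin. The remaining leaves are obtained by taking limits in a foliation chart, as $\bP^1$ and $\R\cup\{\infty\}$ are compact.
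\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:web}]
Take a nonconstant $f\in k\cap L$. By Lemma~\ref{lemma:levels}, $K(f)=L$, so $P$ has degree $d=[L:K]\leq m$. Put
\[
\omega=dz_n+\sum_{j<n}p_j\,dz_j=\frac{df}{\partial_nf}.
\]
Let $\gamma$ run over the $d$ embeddings of $L$ into $K^a$ over $K$. The $p_j$ generate $L$, so the forms $\gamma(\omega)$ are pairwise nonproportional. The Galois group permutes them transitively. Their product is therefore an irreducible element of $K[dz]$. Multiply it by an element of $K$ to obtain $\Omega\in\sO[dz]$ with coprime coefficients. By Gauss's lemma $\Omega$ is irreducible.

Let $P'=\sum_jP_{z_j}dz_j$, a binary form of degree $d$ in $t$. Any simple root $t_i$ of $P$ satisfies $P'(z,t_i)=-P_t(z,t_i)\,dt_i$. Hence
\begin{equation}\label{eq:res}
\Res_t(P,P')=(-f_d)^d\prod_{i=1}^d P_t(z,t_i)\,dt_i .
\end{equation}
Applying \eqref{eq:res} to the roots $\gamma(f)\in K^a$ shows that $\Res_t(P,P')$ is a nonzero meromorphic multiple of $\Omega$. Applying it to the holomorphic roots near a generic point shows that there $\Omega$ is proportional to $dt_1\cdots dt_d$. These factors are pairwise nonproportional at a generic point, since $\Omega$ is irreducible and so has nonzero discriminant with respect to $dz_n$. Thus $\Omega$ is a $d$-web, and $P$ is its first integral.

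The form $\omega$ divides $\Omega$ in $\sM[dz]$, and $\omega(X_j)=0$. So $\Omega$ vanishes on $T^{(1,0)}H$ along $H'$, and by continuity along $H^*$ near the origin. This proves (i) and (ii).

Suppose a web $\Omega_1$ extends the Levi-foliation. Then $\Omega_1$ vanishes on the span of the $X_j$ over $\sM$, so $\omega$ divides $\Omega_1$ in $L[dz]$. Each $\gamma(\omega)$ then divides $\Omega_1$ as well. Hence $\Omega$ divides $\Omega_1$ in $K[dz]$, and by Gauss's lemma in $\sO[dz]$.
\end{proof}

\section{The curve of leaves at a degenerate singularity}

The first integral used so far need not be real on $H$. To obtain the model hypersurface we pass to a real one.

\begin{proof}[Proof of Theorem~\ref{thm:model}]
If $g\in k$ is nonconstant, then so is one of $g+g^*$ and $i(g-g^*)$. Thus there is a nonconstant $f\in k$ with $f^*=f$. Let $P$ be its minimal polynomial as above, and put $F=(f_0,\ldots,f_e)$. By Lemma~\ref{lemma:levels}, the image of $F$ lies in no $\Pi_t$, and (i) holds.

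In $\sM$ we have $P(z,f)=0$, and conjugation gives $\bar P(w,f)=0$. Therefore $\rho$ divides
\[
\Delta(z,w)=\Res\bigl(F(z),\bar F(w)\bigr).
\]
Suppose $\bar F(w_0)\neq0$. The form $\bar P(w_0,\cdot)$ then has $e$ zeros $t_1,\ldots,t_e$ in $\bP^1$, counted with multiplicity. Up to a nonzero constant, $\Delta(z,w_0)$ is $\prod_iP(z,t_i)$. By Lemma~\ref{lemma:levels},
\begin{equation}\label{eq:nonzero}
\bar F(w_0)\neq0\quad\text{implies}\quad\Delta(\cdot,w_0)\not\equiv0 .
\end{equation}
In particular $\Delta\not\equiv0$. So $F^{-1}(\sH_e)=\{\Delta(z,\bar z)=0\}$ is a proper subvariety. It contains the irreducible germ $H$ of dimension $2n-1$, which proves (ii).

Now let the origin be degenerate. Then $\rho(z,0)\equiv0$, so $\Delta(z,0)\equiv0$, and \eqref{eq:nonzero} gives $F(0)=0$. This is (iii).

To prove (iv) we apply \S\ref{sec:fibres} a second time, now to the projection of $\{P=0\}$ to the $t$-line. As $P(0,t)\equiv0$, we are in case (B) with $x=z$ and $r=P$. The generic linear change of $z$ required there can be chosen to preserve the normalization of \S\ref{sec:web}. The fraction field of $\sO[t]/(P)$ is $K(f)$. From $P_{z_j}(z,f)=-P_t(z,f)\,\partial_jf$ and Lemma~\ref{lemma:levels} we obtain $P_{z_j}/P_{z_n}=p_j$ in this field. So the derivations $\delta_j$ of case (B) agree with the $X_j$ on $K$, and hence on $K(f)$. Their common kernel is $k_0=k\cap K(f)$. By Lemma~\ref{lemma:finite}, $k_0$ is a finite extension of $\C(f)$.

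The $X_j$ preserve $K(f)$, because $L\subset K(f)\subset E$. By (D2), the minimal polynomial over $K(f)$ of any element of $k$ has coefficients in $k_0$. Its degree is at most $m$ by \eqref{eq:deg}. The primitive element theorem gives $[k:k_0]\leq m$. Hence $k$ is a finite extension of $\C(f)$, which proves (iv).
\end{proof}

To detect algebraic leaves we use a Wronskian, the device known for foliations as the extactic determinant; see~\cite{Pe}.

\begin{proof}[Proof of Theorem~\ref{thm:alg}]
We claim that $z_1,\ldots,z_n$ are algebraically dependent over $k$. Suppose not. Fix $\nu$, and let $g_1,\ldots,g_N$ be the monomials in $z$ of degree at most $\nu$. Consider the vectors $(\theta g_1,\ldots,\theta g_N)\in E^N$, where $\theta$ runs over all compositions of the $X_j$, including the identity.

These vectors span $E^N$. Otherwise there is a nonzero $c\in E^N$ with $\sum c_i\,\theta g_i=0$ for all $\theta$. Choose $c$ with as few nonzero entries as possible, one of them equal to $1$. Applying $X_j$ shows that $X_jc$ satisfies the same equations and has fewer nonzero entries. So $X_jc=0$ for all $j$. Then $c\in k^N$ and $\sum c_ig_i=0$, contrary to our assumption.

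Hence there are $\theta_1,\ldots,\theta_N$ with $\det(\theta_lg_i)\neq0$. This determinant is $a_\nu/\rho_{z_n}^{\ell}$ for some $\ell$, where $a_\nu\notin(\rho)$ is a polynomial in $z$ and the derivatives of $\rho$. In particular, all the $a_\nu(z,\bar z)$ are defined on one neighbourhood $U$ of the origin. The $X_j$ are tangent to the leaves. So if the leaf through $q\in H'\cap U$ lies in an algebraic hypersurface of degree at most $\nu$, then $a_\nu(q,\bar q)=0$.

The set $H'$ is semianalytic, so its connected components are locally finite~\cite{BM}. Taking $U$ to be a small ball, we can therefore choose a component $H_0$ of $H'\cap U$ with the origin in its closure. By hypothesis the zero sets of the $a_\nu$ cover $H_0$. By Baire's theorem and the identity theorem, some $a_\nu$ vanishes on all of $H_0$. Its zero set in $H$ then has dimension $2n-1$ at the origin, so $a_\nu\in(\rho)$. This contradiction proves the claim.

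By Theorem~\ref{thm:model}, $k$ has transcendence degree $1$ over $\C$. By the claim, $k(z_1,\ldots,z_n)$ has transcendence degree at most $n$, so it is algebraic over $\C(z)$. Take a nonconstant $f=f^*$ in $k$, and an irreducible polynomial $G\in\C[z,t]$ with $G(z,f)=0$. Exactly as for $\Delta$ above, the resultant in $t$ of $G(z,t)$ and $\bar G(w,t)$ is nonzero and divisible by $\rho$. It is a polynomial in $z$ and $w$, and the theorem follows.
\end{proof}

\begin{example}
Let $\varphi$ be real-analytic on the unit circle, and let $M$ be the union of the curves $z_2=\lambda z_1+\varphi(\lambda)z_1^2$, $\abs{\lambda}=1$. Brunella~\cite{Br07} suggested that $M$ can be real-analytic at the origin only if $\varphi$ is algebraic. Let us confirm that $\varphi$ must be an algebraic function.

Suppose $M$ lies in a proper real-analytic germ, and let $H$ be the smallest one. It is irreducible because the circle is connected, and it is Levi-flat by~\cite[Lemma 2.2]{BG}. It is degenerate because $\rho(z,0)$ vanishes on all the curves. On $M$ the slope of the leaves is $-p_1=\lambda+2\varphi(\lambda)z_1$. Thus
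\[
\lambda=p_1+\frac{2z_2}{z_1},\qquad \varphi(\lambda)=-\frac{p_1}{z_1}-\frac{z_2}{z_1^2}
\]
are elements of $k$. By Theorem~\ref{thm:model} they are algebraically dependent.
\end{example}

\section{The construction of an isolated singularity}

The hypersurface in Theorem~\ref{thm:example} is a variant of Brunella's family, with the circle replaced by a lemniscate. To show that it is a subvariety we follow~\cite[\S5]{Le15}: we complexify the parametrization, apply the proper mapping theorem, and inspect the real points of the image. In~\cite{Le15} extra real points appear and have to be absorbed into the hypersurface. Here the complexified parameter curve is embedded, and no extra points appear.

Let $C\subset\bP^1\times\bP^1$ be the curve of bidegree $(d,d)$ given by
\[
(u^d-2)(v^d-2)=1 .
\]
It is the preimage under $(u,v)\mapsto(u^d,v^d)$ of the graph of a M\"obius map taking $0$ and $\infty$ to $3/2$ and $2$. At each point of $C$ at least one of $u$, $v$ is different from $0$ and $\infty$, so $C$ is smooth. It is connected, being ample. The involution $(u,v)\mapsto(\bar v,\bar u)$ preserves $C$, and its fixed points are the points $(u,\bar u)$ with $\abs{u^d-2}=1$. Put
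\[
s=(u^d-2)v,\qquad \tilde s=(v^d-2)u .
\]
On $C$ we have $s^d=(u^d-2)^{d-1}(2u^d-3)$, a polynomial of degree $d^2$ in $u$. So $s$ is holomorphic where $u\neq\infty$, and $s/u^d$ is holomorphic where $u\neq0$. The same holds for $\tilde s$ with $v$ in place of $u$.

\begin{lemma}\label{lemma:construct}
The set $H$ of Theorem~\ref{thm:example} is an irreducible Levi-flat germ at the origin with $H^*=H\setminus\{0\}$. The origin is degenerate, and $m=d$.
\end{lemma}

\begin{proof}
Let $S=\{(u,z)\in\bP^1\times\C^2:z_2=uz_1\}$ be the blowup of $\C^2$ at the origin, with exceptional curve $\bP^1$. Let $Z\subset S\times S$ be the set of $(u,z,v,w)$ with $(u,v)\in C$. It is a vector bundle of rank two with zero section $C$. Define $\Phi\colon Z\to\C^2\times\C^2$ by
\[
\Phi=\bigl(z_1,\;z_2+sz_1^d,\;w_1,\;w_2+\tilde sw_1^d\bigr).
\]
This map is holomorphic, since $sz_1^d=(s/u^d)z_2^d$, and likewise for $\tilde s$.

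Near $C$, the map $\Phi$ lifts to a holomorphic map $\tilde\Phi\colon Z\to S\times S$. Indeed, in the first factor the slope of the image is $u+sz_1^{d-1}$, and its reciprocal is $u^{-1}/\bigl(1+(s/u^d)z_2^{d-1}\bigr)$. The second factor is similar. As $d\geq2$, the lift is the identity on $C$. Along $C$, its differential maps the fibres of $Z$ isomorphically onto the normal spaces of $\bP^1\times\bP^1$. So $\tilde\Phi$ is an injective immersion along the compact set $C$, and it embeds a tube $Z_\epsilon=\{\abs{z}<\epsilon,\ \abs{w}<\epsilon\}$.

For small $\epsilon$, the norms of the two halves of $\Phi$ are comparable to $\abs{z}$ and $\abs{w}$. Hence $\Phi|_{Z_\epsilon}$ is proper over a small neighbourhood of the origin, and by Remmert's theorem its image there is a complex hypersurface $\sX$. The germ of $\sX$ is irreducible because $C$ is connected. Let $\rho$ be its reduced equation. Over $\{z\neq0,\ w\neq0\}$, the map $\Phi$ is an embedding onto $\sX$.

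The map $\Phi$ intertwines the involutions
\[
(u,z,v,w)\mapsto(\bar v,\bar w,\bar u,\bar z)\qquad\text{and}\qquad(z,w)\mapsto(\bar w,\bar z).
\]
A point $(q,\bar q)\in\sX$ with $q\neq0$ has only one preimage in $Z_\epsilon$, which must then be a fixed point. The fixed points form a totally real $3$-manifold, and the first half of $\Phi$ restricted to it is the parametrization of $H$. It follows that near the origin $H=\{\rho(z,\bar z)=0\}$, and that $H\setminus\{0\}$ is a real-analytic $3$-manifold foliated by complex curves. Distinct leaves meet at the origin, so the origin is singular.

If $g(z,\bar z)$ vanishes on $H$, then $g\circ\Phi$ vanishes on the fixed manifold near $C$, and hence on a neighbourhood of $C$. So $\rho$ divides $g$. The ideal of $H$ is therefore the prime ideal $(\rho)$, and $H$ is irreducible. As $\sX$ contains $\{w=0\}$, the origin is degenerate.

Near $\bP^1\times\bP^1$, the pullback of $\rho$ to $S\times S$ has divisor
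\[
\tilde\Phi(Z_\epsilon)+m\,(\bP^1\times S)+m\,(S\times\bP^1).
\]
The first term meets $\bP^1\times\bP^1$ transversally along $C$. So on a curve $\bP^1\times\{v\}$ the three terms have degrees $d$, $-m$, and $0$. The divisor is principal, and hence $m=d$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:example}]
Let $\Omega$ be the web of Theorem~\ref{thm:web}. Its order is at most $m=d$, and it remains to show that it is at least $d$.

For $c=(u,v)\in C$ with $u\neq\infty$, consider the curve $\Lambda_c$ given by $\xi\mapsto(\xi,u\xi+s\xi^d)$. The value of $\Omega$ on its velocity vector is a holomorphic function of $(\xi,c)$ near the connected set $\{0\}\times(C\cap\{u\neq\infty\})$. This function vanishes when $c$ is a fixed point of the involution, because $\Lambda_c$ is then a leaf. Therefore it vanishes identically.

Choose $u_0$ with $u_0^d\neq2$ over which $C$ has $d$ distinct points $c_1,\ldots,c_d$. The values $s(c_i)$ are distinct, and $u$ is a local coordinate near each $c_i$. For small $\xi\neq0$ and $u_1$ near $u_0$, the equation $u+s\xi^{d-1}=u_1$ has a solution $c_i'$ near each $c_i$. The $d$ curves $\Lambda_{c_i'}$ pass through $(\xi,u_1\xi)$ with slopes
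\[
u_1+(d-1)\,s(c_i')\,\xi^{d-1},\qquad i=1,\ldots,d,
\]
which are distinct. So $\Omega$ vanishes in $d$ distinct directions at every point of an open set, and its order is at least $d$. By Theorem~\ref{thm:web}(iii), no web of lower order extends the Levi-foliation.
\end{proof}

The product $H\times\C^{n-2}$ has the same $m$ and the same order of the web, and its singular set has dimension $2n-4$. So the bound in Theorem~\ref{thm:web} is sharp in every dimension.

\end{document}
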